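\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\renewcommand\P{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\K{{\mathbb K}}
\newcommand\Ex{{\mathbf E}}
\newcommand\F{{\mathcal F}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cN{{\mathcal N}}
\renewcommand\phi{\varphi}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\newcommand\Id{\operatorname{Id}}
\newcommand\bdim{\overline{\dim}_B}

\begin{document}

\title[INTERSECTIONS OF JULIA SETS]{THE NONLINEARITY OF ITERATES AND INTERSECTIONS OF JULIA SETS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Furstenberg's intersection conjecture for rational maps. Let $f$ and $g$ be hyperbolic, and suppose that no algebraic correspondence relates $f$ to $g$, or either map to its complex conjugate. Then every conformal image of $J(f)$ meets $J(g)$ in a set of dimension at most $\max\{0,\dim J(f)+\dim J(g)-2\}$. The bound is sharp, and it holds more generally for expanding invariant sets of non-exceptional maps. The proof uses the limits of the nonlinearity of $f^n$ along backward orbits.
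\end{abstract}

\maketitle

\section{Introduction}

The nonlinearity and the Schwarzian derivative of a holomorphic function $f$ are
$$N_f=\frac{f''}{f'},\qquad S_f=N_f'-\frac12N_f^2 .$$
For a polynomial of degree $d$, Ye \cite{Ye} found the limits of $N_{f^n}/d^n$ and $S_{f^n}/d^{2n}$ on the Fatou set, and suggested that a different scaling could give information about the Julia set $J(f)$. He also showed that, in a fixed degree, knowing the differentials $S_{f^n}dz^2$ up to affine maps amounts to knowing $J(f)$ up to an affine map.

Here we let $f$ be a rational map of degree at least two, and we scale by the derivative along a backward orbit $x_0,x_{-1},x_{-2},\dots$ in $J(f)$:
\begin{equation}\label{limits}
\lim_{n\to\infty}\frac{N_{f^n}(x_{-n})}{(f^n)'(x_{-n})},\qquad
\lim_{n\to\infty}\frac{S_{f^n}(x_{-n})}{(f^n)'(x_{-n})^2}.
\end{equation}
We use these limits to determine how large a set two different Julia sets can have in common.

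\bigskip

{\bf Example 1.} For $f(z)=z^d$ the two limits are $1/x_0$ and $-1/(2x_0^2)$, whichever backward orbit is chosen. For $f(z)=z^2+c$ the first limit is
$$\sum_{k\geq1}\frac{1}{2^k\,x_{-1}\cdots x_{-k+1}\,x_{-k}^2},$$
which in general depends on the orbit. All our results come from this dependence.

\bigskip

{\bf Intersections of Julia sets.} A nonempty compact set $X$ is {\em expanding} for $f$ if $f(X)\subset X$ and some iterate of $f$ has spherical derivative greater than $1$ on $X$. The Julia set of a hyperbolic map is an example. The Hausdorff dimension $\dim X$ of an expanding set equals its upper box dimension $\bdim X$; see \cite{Fa}.

A map is {\em exceptional} if it is a Latt\`es map, or is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial up to sign. Two maps $f$ and $g$ are {\em related} if, for some $a,b\geq1$, the map $f^a\times g^b$ has a preperiodic irreducible algebraic curve in $\P^1\times\P^1$ which is neither horizontal nor vertical. We call $f$ {\em real} if it is related to $\bar f(z)=\overline{f(\bar z)}$.

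\begin{theorem}\label{main}
Let $f$ and $g$ be non-exceptional rational maps which are not related, and let $X$ and $Y$ be expanding sets for $f$ and $g$. Let $\sigma$ be any conformal map from an open subset of $\P^1$ into $\P^1$, and let $A$ be a compact subset of $X\cap\sigma^{-1}(Y)$.
\begin{enumerate}
\item If $f$ is not real, and either $g$ is not real or $\dim Y\geq1$, then
$$\bdim A\leq\max\{0,\ \dim X+\dim Y-2\}.$$
\item In all cases, $\bdim A\leq\max\{0,\ \dim X+\dim Y-1\}$.
\end{enumerate}
\end{theorem}

Distinct non-exceptional polynomials $z^2+c$ are not related \cite{GNY}. So for any two distinct non-real hyperbolic parameters $c$ and $c'$,
$$\dim\,(J_c\cap J_{c'})\leq\max\{0,\ \dim J_c+\dim J_{c'}-2\},$$
and this remains true when $J_c$ is moved by an arbitrary conformal map.

\medskip

{\bf Remark.} Both bounds are sharp. By the intersection theorems of Kahane and Mattila \cite[Chapter 13]{Ma}, affine maps $\sigma$ come arbitrarily close to the first bound. They come arbitrarily close to the second when $X,Y\subset\R$, as happens for $J_c$ with $c<-2$. The classical slicing inequality gives (1) for almost every translate of $\sigma$; the theorem says that there are no exceptions. For a non-hyperbolic map, the theorem covers the expanding subsets of the Julia set but not the whole Julia set.

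\bigskip

{\bf Intersections with curves.} The same method applies to a single map.

\begin{theorem}\label{curves}
Let $X$ be an expanding set of a rational map which is neither exceptional nor real. For every compact $C^1$ arc $\gamma$,
$$\bdim(X\cap\gamma)\leq\max\{0,\ \dim X-1\}.$$
\end{theorem}

\bigskip

{\bf Inclusions.} In the next statement $f$ need not be hyperbolic, and either map may be real.

\begin{theorem}\label{inclusion}
Let $f$ be a rational map whose Julia set is not contained in a circle, and let $g$ be hyperbolic. Suppose that a nonconstant holomorphic map on a disc $D$ meeting $J(f)$ sends $J(f)\cap D$ into $J(g)$. Then $f$ and $g$ are related.
\end{theorem}

\bigskip

{\bf Rigidity of the limits.} Let $X\subset\C$ be expanding. A {\em history} of $x_0\in X$ is a backward orbit $\hat x=(x_{-n})_{n\geq0}$ in $X$. The nonlinearities of the inverse branches of $f^n$ along $\hat x$ converge near $x_0$ to a holomorphic function $N_{\hat x}$. The algebraic hypotheses enter our proofs only through the following statement.

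\begin{theorem}\label{rigid}
Let $f,g$ and $X,Y\subset\C$ be as in Theorem \ref{main}, and let $\sigma$ be a conformal germ sending $x_0\in X$ to $y_0\in Y$. At most countably many pairs of histories of $x_0$ and $y_0$ satisfy
\begin{equation}\label{adapted}
N_{\hat x}=(N_{\hat y}\circ\sigma)\,\sigma'+N_\sigma .
\end{equation}
\end{theorem}

To prove Theorem \ref{main}, we magnify the largest intersections and obtain a stationary family of curves which meet $X\times Y$ in large sets. By Theorem \ref{rigid}, different curves of the family pass through a typical point in the same direction. These curves drift apart. We show that the drift makes the transverse distribution of the family almost invariant under small translations. The transverse dimension is therefore full, which leaves only the stated amount for the intersections.

\medskip

Notes: the question of when two maps have the same Julia set goes back to Julia; see \cite{BE,Be,Le,LP}. Dujardin, Favre and Gauthier \cite{DFG} and Ji and Xie \cite{JX} treat local maps which carry one Julia set {\em onto} another. Inclusions of Julia sets arise in \cite{Sa}. Neither inclusions nor partial overlaps can be inverted, so they do not directly produce the local symmetries on which \cite{Le,LP,DFG,JX} rely.

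For $z^2$ and $z^3$ acting on the unit circle, bound (2) was conjectured by Furstenberg \cite{Fu}. It was proved by Shmerkin \cite{Sh} and Wu \cite{Wu}, and again by Austin \cite{Au}. These proofs use the fact that the slope of a line evolves by an irrational rotation under magnification, which fails for nonlinear maps. Sums of nonlinear Cantor sets were treated in \cite{HS}. We know of no earlier sharp bound valid for every intersection of nonlinear Julia sets.

We borrow several ideas. The magnification process is Furstenberg's, and the space on which we run it is a form of the lamination of Lyubich and Minsky \cite{LM}. The observation that an isometric factor carries little information is central to \cite{Wu,Au}. The drift argument is modelled on \cite{BQ,EM}. The surface of germs in \S\ref{proofrigid} is adapted from Inou \cite{In}, and Step 2 there is a non-autonomous version of a theorem of Eremenko \cite{Er}.

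\bigskip
\section{Basic properties of the limits}

\subsection{Histories and chains}\label{chains}
An expanding set contains no critical point and lies in the Julia set. Our statements are unaffected by conjugating a map or passing to an iterate. So we assume that $X\subset\C$ and $|f'|\geq3$ on $X$, and likewise for $g$ and $Y$.

Choose $r_0>0$ so that, for each $x\in X$, the branch of $f^{-1}$ taking $f(x)$ to $x$ is defined on $D(f(x),2r_0)$ and has derivative of modulus at most $1/2$ there. Let $f^{-n}$ be the composition of these branches along a history. The cocycle identity
$$N_{F\circ G}=(N_F\circ G)\,G'+N_G$$
and Koebe's theorem show that $N_{f^{-n}}$ converges on $D(x_0,r_0)$ at a geometric rate, uniformly in the history. Hence
$$\phi_{\hat x}=\lim_{n\to\infty}\frac{f^{-n}-x_{-n}}{(f^{-n})'(x_0)}$$
exists and is univalent on this disc. Its nonlinearity is $N_{\hat x}$. The limits \eqref{limits} are the negatives of its nonlinearity and its Schwarzian derivative at $x_0$.

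Extend the history forward, choose $v_0\neq0$, and define $v_k$ for $k\in\Z$ by $v_{k+1}=f'(x_k)v_k$. The associated {\em chain} is the sequence of functions
\begin{equation}\label{chain}
\Phi_k(\xi)=\lim_{n\to\infty}f^{k+n}(x_{-n}+v_{-n}\xi),\qquad k\in\Z .
\end{equation}
Near $0$ we have $\Phi_0(\xi)=\phi_{\hat x}^{-1}(v_0\xi)$. By Koebe's theorem $\Phi_k$ is univalent for $|\xi|<r_0/(4|v_k|)$, and it has an inverse branch on $D(x_k,r_0)$. Since $\Phi_{k+1}=f\circ\Phi_k$, each $\Phi_k$ is meromorphic on $\C$.

The limit \eqref{chain} is unchanged if the affine maps in it are replaced by maps with the same $1$-jets whose nonlinearities tend to $0$ locally uniformly. Together with Koebe's distortion theorem, this gives two facts.
\begin{itemize}
\item[(a)] If $\Phi_k(\xi_0)\in X$ for all $k$, then $(\Phi_k(\xi_0+\cdot))_k$ is a chain.
\item[(b)] Let $z_n\in X$ and $0\neq w_n\to0$. Choose $l_n$ so that $|(f^{l_n})'(z_n)w_n|$ stays in a compact subset of $(0,\infty)$. Along a subsequence, the maps $f^{l_n+k}(z_n+w_n\xi)$, $k\in\Z$, converge to a chain.
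\end{itemize}

\subsection{Results from the literature}
Let $\mu_f$ be the measure of maximal entropy of $f$. It has support $J(f)$ and continuous local potentials, and $f^*\mu_f=(\deg f)\mu_f$. We use three known theorems.
\begin{itemize}
\item[(L)] If $f$ is not exceptional and $D$ is a disc meeting $J(f)$, then only finitely many holomorphic maps $\chi:D\to\P^1$ satisfy $\chi^*\mu_f=\mu_f$. This is Levin's theorem \cite{Le}, in the form of \cite[Corollary 2.4]{DFG}.
\item[(JX)] If $f$ is not exceptional, and a conformal map on a disc meeting $J(f)$ pulls $\mu_g$ back to a positive multiple of $\mu_f$, then $f$ and $g$ are related \cite[Theorem 1.7]{JX}.
\item[(EF)] If $F$ is meromorphic of positive order and $H$ is transcendental entire, then $F\circ H$ has infinite order \cite{EF}.
\end{itemize}

Since $\mu_f$ has bounded potentials, the order of a meromorphic function $F$ is the growth exponent of $F^*\mu_f(D(0,R))$. Members of a chain have finite order. Indeed, $\Phi_{-n}$ is univalent on $D(0,R)$ for some $n=O(\log R)$, and then $\Phi_0^*\mu_f(D(0,R))\leq(\deg f)^n$.

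\subsection{Curves which are straight for many histories}\label{proofrigid}

\

\medskip
{\bf Proof of Theorem \ref{rigid}.} Call a pair of histories {\em adapted} if it satisfies \eqref{adapted}. The equation says that $\phi_{\hat y}\circ\sigma\circ\phi_{\hat x}^{-1}$ is affine. So an adapted pair carries chains $(\Phi_k)$ and $(\Psi_k)$ with $\Psi_0=\sigma\circ\Phi_0$ near $0$. Fix such a pair.

The irreducible germs of analytic curves at all points of $\P^1\times\P^1$ form a disconnected Riemann surface, with charts given by normalization. It has two projections $\pi_1,\pi_2$ to $\P^1$. Every nonconstant holomorphic map from a connected Riemann surface to $\P^1\times\P^1$ lifts to it, and $f\times g$ acts on it with fibres of bounded size.

Let $S=S_0$ be the component containing the graph of $\sigma$. The map $(\Phi_{-k},\Psi_{-k})$ lifts to a map $H_k$ from $\C$ to a component $S_k$, so no $S_k$ is hyperbolic. The map $(f\times g)^k$ induces $P_k:S_k\to S$ with $H_0=P_k\circ H_k$.

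\medskip
{\em Step 1: $S$ is not compact.} Suppose it is, and let $e_1,e_2$ be the degrees of $\pi_1,\pi_2$ on $S$. Then $\pi_1^*\mu_f/e_1-\pi_2^*\mu_g/e_2=dd^cF$ for a bounded function $F$.

For large $R$ choose $a$ and $b$ so that $\Phi^R(\xi)=\Phi_{-a}(R\xi)$ and $\Psi^R(\xi)=\Psi_{-b}(R\xi)$ are univalent on the unit disc, with derivatives at $0$ bounded above and below. Then
$$\frac{(\deg f)^a}{e_1}(\Phi^R)^*\mu_f-\frac{(\deg g)^b}{e_2}(\Psi^R)^*\mu_g=dd^c\big(F(H_0(R\xi))\big).$$
Divide by the larger coefficient and let $R\to\infty$ along a subsequence. The right side tends to $0$. The two maps converge to univalent maps which send $0$ into $X$ and $Y$. The pullbacks of $\mu_f$ and $\mu_g$ by these limits are nonzero, and hence proportional. By (JX), $f$ and $g$ are related, a contradiction.

It follows that each $S_k$ is $\C$ or $\C^*$. The maps $S_{k+1}\to S_k$ have bounded fibres, so they are rational functions. Put $n_k=\deg P_k$.

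\medskip
{\em Step 2: the nondecreasing sequence $n_k$ is bounded.} Suppose that $n_k\to\infty$. Then the entire function $H_0$ is transcendental. Since $S$ is not compact, one of $\pi_1,\pi_2$ has an essential singularity at a puncture of $S$. By symmetry we take it to be $\pi_1$, at $\infty$.

The measure $\nu=(\pi_1\circ\exp)^*\mu_f$ on $\C$ has period $2\pi\sqrt{-1}$. Fix a large multiple $R$ of $2\pi$, and let $m_i$ be the $\nu$-measure of the square $[iR,(i+1)R)\times[0,R)$. By Picard's theorem $\sum_{i\geq0}m_i=\infty$.

On the other hand, $m_i$ grows subexponentially. Indeed, $\Phi_0=\pi_1\circ H_0$ has finite order. If $S=\C$, then $\pi_1$ has order zero by (EF). If $S=\C^*$, then $H_0=\exp\circ H$ with $H$ entire. In that case $\pi_1\circ\exp$ has finite order, directly if $H$ is a polynomial and by (EF) otherwise.

There are therefore arbitrarily large $i$ with
\begin{equation}\label{doubling}
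m_i>0,\qquad m_{i-1}\leq2m_i,\qquad m_{i+1}\leq2m_i .
\end{equation}
If not, then for large $i$ an inequality $m_{i+1}>2m_i>0$ would propagate to the right and give exponential growth. So $m_i\leq m_{i-1}/2$ for all large $i$, and the sum would converge.

Fix $k$ with $n_k>2R$. Let $\Sigma$ be the open square of side $3R$ concentric with the $i$-th square. We choose $i$ satisfying \eqref{doubling}, so large that $\exp(\Sigma)$ contains no critical value of $P_k$.

We claim that $\exp:\Sigma\to S$ lifts to $S_l$ for every $l\geq k$. Write $P_l=P_k\circ Q$. Pulling back the rational function $P_l$ by $\exp$ gives a branched cover of $\Sigma$ of degree $n_k\deg Q$. The map $\exp$ is at most $(3R/2\pi)$-to-one on $\Sigma$, the map $Q$ has $2\deg Q-2$ critical points, and $S_l$ has at most two punctures. A component of degree $e>1$ has total ramification at least $e/2$. So the components which are ramified or meet a puncture have total degree at most $4(3R/2\pi)\deg Q$. This is less than $n_k\deg Q$, and any remaining component gives the lift.

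Compose such a lift with $\pi_1$ and an iterate of $f$. We obtain, for every $l\in\Z$, a holomorphic map $\chi:\Sigma\to\P^1$ with $\chi^*\mu_f=(\deg f)^{-l}\nu$. Choose $l$ so that the middle square has mass between $1/(30\deg f)$ and $1/30$. By \eqref{doubling}, $\chi$ omits a set of $\mu_f$-measure at least $1/2$. Since $\mu_f$ has no atoms, $\chi$ omits three points whose mutual distances are bounded below.

Rescale $\Sigma$ to a fixed square and let $R\to\infty$. By Montel's theorem a subsequence of the maps $\chi$ converges. For the limit $\chi_\infty$, the measure $\chi_\infty^*\mu_f$ is nonzero and invariant under all vertical translations within the square. Conjugate these translations by $\chi_\infty$ near a noncritical point of the support. This gives infinitely many maps preserving $\mu_f$ on one disc, contrary to (L).

\medskip
{\em Step 3: counting.} By Step 2 there is $k$ such that $S_l\to S_k$ is injective for all $l\geq k$. The maps $H_l$ are injective on discs whose radii tend to infinity. Hence $H_k$ is injective, so $S_k=\C$ and $H_k$ is affine.

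The germ $H_k(0)$ is determined by $\sigma$ and $(k,x_{-k},y_{-k})$. These data therefore determine $(\Phi_{-k},\Psi_{-k})$ up to a linear change of $\xi$, and they take only countably many values. It remains to show that a given function is the member $\Phi_0$ of only finitely many chains of $f$; the same argument applies to $g$.

Let $\Phi^1,\dots,\Phi^s$ be distinct chains with the same $\Phi_0$. Their histories are distinct. So for large $n$ the maps $\Phi^i_{-n}\circ(\Phi^1_{-n})^{-1}$, $1\leq i\leq s$, are distinct. They are defined on a disc of radius $r_0$ centred on $X$, and they pull $\mu_f$ back to itself. Such a disc contains one of finitely many fixed discs centred on $X$. By (L), $s$ is bounded.\qed

\bigskip
\section{Geometric limits of intersections}

\subsection{The space of chains}
Let $M_X$ be the set of chains of $(f,X)$, modulo shifts of the index. It is a compact metrizable space, with the topology induced by the pairs $(\hat x,v_0)$. We represent each class by the unique chain with $|v_0|\leq\eps_0<|v_1|$. The constant $\eps_0$ is so small that, for $k=-1,0,1$, the map $\Phi_k$ is univalent on $|\xi|<100$ and $|\Phi_k'/v_k-1|<1/100$ there.

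We treat two settings together.
\begin{itemize}
\item[(I)] $M=M_X$, $Z=X$, $E=\C$, $\K=\R$, $U=\R$, $W=\sqrt{-1}\,\R$, and $\tau(\xi)=\operatorname{Im}\xi$. Put $\delta=\dim X$.
\item[(II)] $M=M_X\times M_Y$, $Z=X\times Y$, $E=\C^2$, $\K=\C$, $U$ is the diagonal, $W=\{0\}\times\C$, and $\tau(\xi_1,\xi_2)=\xi_2-\xi_1$. Put $\delta=\dim X+\dim Y$.
\end{itemize}
We identify both $U$ and $W$ with $\K$, so that $\tau$ is the projection to $W$ along $U$. In (II) all operations are performed coordinatewise.

For $q\in M$ let $\Phi_q$ be the member of index $0$, viewed as a map on $E$. Put
$$z(q)=\Phi_q(0)\in Z,\qquad v(q)=\Phi_q'(0).$$
We write $\Phi_q^*$ for any of the maps obtained by using an index $-1$, $0$ or $1$ in each coordinate.

For $\xi\in E$, let $q+\xi$ be the class of the sequence $(\Phi_k(\xi+\cdot))_k$. It need not belong to $M$. If $q'=q+\xi$ does belong to $M$, and $|\xi|\leq10$, then
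\begin{equation}\label{neighbour}
\Phi_{q'}=\Phi_q^*(\xi+\cdot).
\end{equation}
Since $|v_{k+1}/v_k|\geq3$, the indices in \eqref{neighbour} are determined by $v(q)$ and any good enough approximation of $v(q')$.

Finally let $T:M\to M$ be the homeomorphism which replaces $\Phi_k(\xi)$ by $\Phi_k(\xi/2)$. Then $T(q+\xi)=Tq+2\xi$. In each coordinate, $z(Tq)$ is either $z(q)$ or its image under the rational map. Which case occurs depends only on $(z(q),v(q))$. So the $\sigma$-algebras $\F_i$ generated by $(z,v)\circ T^{-i}$ increase with $i$.

\subsection{The largest dimension of an intersection}
For $q\in M$ put
$$K_q=\{\xi\in U:\ |\xi|\leq1,\ q+\xi\in M\}.$$
Let $\cN_L$ be the least number such that every $K_q$ can be covered by $\cN_L$ open balls of radius $2^{-L}$. Define
$$\Gamma=\limsup_{L\to\infty}\frac{\log_2\cN_L}{L}.$$
We write $\Gamma(X)$ in setting (I) and $\Gamma(X,Y)$ in setting (II).

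\begin{lemma}\label{cover}
Consider a $C^1$-compact family of maps $\gamma$ from a closed ball of $\K$ to $E$, holomorphic in setting {\rm(II)}, such that no coordinate of $\gamma'$ vanishes. For every $\eps>0$ there is $C$ such that, for all $\gamma$ and $j$, the set
$$Z_j(\gamma)=\{\xi:\ \operatorname{dist}(\gamma(\xi),Z)\leq2^{-j}\}$$
can be covered by $C2^{(\Gamma+\eps)j}$ balls of radius $2^{-j}$.
\end{lemma}

\proof Fix $L$ with $\cN_L\leq2^{(\Gamma+\eps)(L-1)}$. We claim that there is $k_0$ with the following property. If $k_0\leq k\leq j-k_0$ and $\xi_0\in Z_j(\gamma)$, then $Z_j(\gamma)\cap B(\xi_0,2^{-k})$ can be covered by $\cN_L$ balls of radius $2^{-k-L}$.

If not, take counterexamples with $k\to\infty$ and $j-k\to\infty$. Choose $z\in Z$ within $2^{-j}$ of $\gamma(\xi_0)$. For $|\xi|\leq1$,
$$\gamma(\xi_0+2^{-k}\xi)=z+2^{-k}\gamma'(\xi_0)\xi+o(2^{-k}).$$
Apply fact (b) of \S\ref{chains} in each coordinate to obtain $q\in M$. The sets $X$ and $Y$ are closed and forward invariant. So by fact (a), every limit point of the rescaled sets lies in $K_q$. But $K_q$ is covered by $\cN_L$ open balls of radius $2^{-L}$, a contradiction.

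Recentring the balls on $Z_j(\gamma)$ doubles their radii. The lemma follows by iterating the claim.\qed

\subsection{An invariant measure}
We write $H$ and $I$ for Shannon entropy and mutual information, in base $2$. We write $[x]_k$ for the corner of the dyadic cube of side $2^{-k}$ containing $x$.

Given a probability measure $P$ on $M$, take three independent random variables: $q$ with law $P$, and $\zeta$ and $t$ uniform on the unit cubes of $U$ and $W$. Put
$$\ell=q-\zeta,\qquad\omega=q-\zeta-t .$$
The relation $q-\zeta=q_1-\zeta_1$ is closed. So $\ell$ is a continuous map to a compact metrizable space, and so is $\omega$.

Thus $\ell$ records the curve $\Phi_q(U)$ but hides the position of $z=z(q)$ on it. The variable $\omega$ records only a family of parallel curves, and $t$ says which of them contains $z$. By \eqref{neighbour} we have the following, which we use repeatedly.
\begin{itemize}
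\item[($*$)] Given $\omega$, the variables $[z]_k$ and $([\zeta]_k,[t]_k)$ determine each other, and determine $[v]_k$, up to boundedly many choices. The same holds for $[z]_k$ and $[\zeta]_k$ given $\ell$.
\end{itemize}

\begin{prop}\label{measure}
There is an ergodic $T$-invariant measure $P$ with these properties.
\begin{enumerate}
\item $H([\zeta]_k\mid\ell)=H([\zeta]_k\mid\omega,t)=\Gamma k$. Almost surely, the conditional law of $\zeta$ given $\ell$ vanishes on all sets of dimension less than $\Gamma$.
\item $H([\zeta]_k\mid\omega,[t]_k)=\Gamma k+o(k)$.
\item $H([t]_k\mid\omega)=\beta k+o(k)$ for some $\beta\leq\delta-\Gamma$.
\end{enumerate}
\end{prop}

\proof For any $P$ put $\Lambda(P)=H([\zeta]_1\mid\ell)$. This is the infimum of $-\Ex\log_2\psi([\zeta]_1,\ell)$ over continuous positive probability vectors $\psi(\cdot,\ell)$. Hence $\Lambda$ is concave and upper semicontinuous.

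Let $\zeta^{(i)}=2^i(\zeta-[\zeta]_i)$. Given $[\zeta]_i$, the variables $\ell$ and $T^iq-\zeta^{(i)}$ determine each other. Moreover $[\zeta]_i$ is independent of $(q,\zeta^{(i)})$. The chain rule therefore gives
\begin{equation}\label{additive}
H([\zeta]_k\mid\ell)=\sum_{i=0}^{k-1}\Lambda(T^i_*P).
\end{equation}

Some $K_{q_0}$ contains a $2^{-L}$-separated set with at least $\cN_L$ points. Let $\xi$ be uniform on this set, and let $P_L$ be the law of $q_0+\xi$. Then $\ell$ is a function of $\xi-\zeta$, and $I(\xi;\xi-\zeta)=O(1)$. So for $P_L$,
$$H([\zeta]_L\mid\ell)\geq H(\xi\mid\xi-\zeta)-O(1)\geq\log_2\cN_L-O(1).$$
By \eqref{additive}, a suitable limit of $L^{-1}\sum_{i<L}T^i_*P_L$ is an invariant measure with $\Lambda\geq\Gamma$.

For a convex combination of two measures, the left side of \eqref{additive} differs from the corresponding average by at most $1$. So $\Lambda$ is affine on invariant measures, and its maximum over them is attained at an ergodic measure $P$.

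The pairs $(\omega,t)$ and $(\ell,t)$ determine each other, so $H([\zeta]_k\mid\omega,t)=k\Lambda(P)$. Fix a point $(q_1,\zeta_1,t_1)$ in an atom of $(\omega,[t]_k)$. For any other point of the atom, some $\Phi_{q_1}^*(\zeta-\zeta_1)$ is within $O(2^{-k})$ of $Z$. Lemma \ref{cover} gives $H([\zeta]_k\mid\omega,[t]_k)\leq\Gamma k+o(k)$. This proves $\Lambda(P)=\Gamma$ and (2).

The identity \eqref{additive} also holds pointwise for the information functions. The map $(q,\zeta)\mapsto(Tq,\zeta^{(1)})$ is ergodic, being the product of an ergodic map and a mixing one. By Birkhoff's theorem, the conditional measure of the dyadic cube of side $2^{-k}$ containing $\zeta$ is almost surely $2^{-\Gamma k+o(k)}$. This completes (1).

The proof of \eqref{additive}, with $E$ in place of $U$, shows that $H([\zeta]_k,[t]_k\mid\omega)$ is a constant multiple of $k$. By ($*$) it is at most $H([z]_k)+O(1)\leq\delta k+o(k)$. Subtracting (2) gives (3).\qed

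\medskip
We fix this $P$, and we call $\beta$ the {\em transverse dimension}.

\subsection{Past and future}

\begin{lemma}\label{isometric}
Let $(e_i,\theta_i)_{i\in\Z}$ be a stationary process, with $e_i$ in a finite set and $\theta_i$ in a compact subset of $(\C^*)^n$. Suppose that $\theta_1/\theta_0$ is a function of $e_{\leq1}$. Then $H(e_1\mid e_{\leq0},\theta_0)=H(e_1\mid e_{\leq0})$.
\end{lemma}

\proof Let $\eta$ be independent of the process and uniform in a small neighbourhood of the identity. Given $e_{\leq i}$, the variables $\theta_0\eta$ and $\theta_i\eta$ determine each other. By the chain rule and stationarity,
$$k\,I(e_1;\theta_0\eta\mid e_{\leq0})=I(e_1,\dots,e_k;\theta_0\eta\mid e_{\leq0})\leq I(\theta_0;\theta_0\eta)<\infty$$
for all $k$. So $e_1$ and $\theta_0\eta$ are conditionally independent given $e_{\leq0}$. Now let the neighbourhood shrink.\qed

\begin{prop}\label{past}
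We have $I([z]_k;\omega)=o(k)$. If $\Gamma>0$, then the conditional measures of $P$ given $\F_0$ are not almost all purely atomic.
\end{prop}

\proof Fix a very dense finite subset of $Z$, and let $z^\flat$ be a point of it nearest to $z(q)$. Let the symbol $e(q)$ record $z^\flat$, together with the coordinates in which the rational map is applied when passing to $Tq$. Put $e_i=e(T^iq)$, and let $\mathbf h$ be the entropy rate of this process.

By bounded distortion, $e_0,\dots,e_k$ determine $z$ up to $O(2^{-k})$. Hence $\mathbf h\geq\Gamma$, by ($*$) and Proposition \ref{measure}(1).

The symbols $e_{\leq0}$ determine the inverse branches along the history, on a fixed neighbourhood of $z^\flat$. So they determine the coordinate $\phi$ of \S\ref{chains}, once we normalize it by $\phi(z^\flat)=0$ and $\phi'(z^\flat)=1$. Put $\theta(q)=\phi'(z)v$ and $\theta_i=\theta(T^iq)$. Then
$$\Phi_q(\xi)=\phi^{-1}(\phi(z)+\theta_0\xi).$$
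In the coordinates $\phi$ of $q$ and $Tq$, the dynamics is an affine map determined by $e_{\leq1}$. So Lemma \ref{isometric} applies, and it gives
$$I(e_1,\dots,e_k;\,e_{\leq0},\theta_0)=H(e_1,\dots,e_k)-k\mathbf h=o(k).$$
The variable $\omega$ is determined by $e_{\leq0}$, $\theta_0$ and $y=\phi(z)/\theta_0-\zeta-t$. Since $y$ is a bounded function of $q$ plus independent uniform noise, $I(q;y)<\infty$. This proves the first assertion.

Next, $\F_i$ is generated by $e_{\geq-i}$ and $v(q)$, and $v(T^{-1}q)/v(q)$ is a function of $e_{\geq-1}$. Lemma \ref{isometric}, with time reversed, gives $H(e_{-1}\mid\F_0)=\mathbf h$.

Let $p_i(q)$ be the conditional probability, given $\F_i$, of the actual value of $e_{-i-1}$. If the conditional measures given $\F_0$ are almost all purely atomic, then $\prod_{i\geq0}p_i>0$ almost surely. The stationary sequence $p_i$ then tends to $1$, so it equals $1$. Thus $\mathbf h=0$ and $\Gamma=0$.\qed

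\bigskip
\section{The transverse dimension}

\subsection{Gaussian smoothing}
Let $u$ be a bounded random vector in $\R^m$, $m\leq2$, and let $\cA$ be a $\sigma$-algebra. Let $G$ be a standard Gaussian vector, independent of everything else. For $s\in\R$ put $r=2^{-s}$, and let $p_s$ be the conditional density of $u+rG$ given $\cA$. Define a random function of $w\in\R^m$ by
$$\rho_s[u|\cA](w)=r\,(\nabla\ln p_s)(u+rw).$$
It describes the conditional law of $u$ at scale $r$, as seen from $u$. It does not change when an $\cA$-measurable vector is added to $u$. The following facts are standard in information theory; compare \cite{WV}.

\begin{lemma}\label{gauss}
Write $\rho_s=\rho_s[u|\cA]$, and let $j<J$ be integers. All constants below are absolute.
\begin{enumerate}
\item The matrix $\Id+D\rho_s$ is positive semidefinite, and
$$\int_j^J\Ex\tr(\Id+D\rho_s(G))\,ds=H([u]_J\mid[u]_j,\cA)+O(1).$$
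\item If $\cA\subset\cB$, then
$$\int_j^J\Ex\,\big|\rho_s[u|\cB](G)-\rho_s(G)\big|^2\,ds=I([u]_J;\cB\mid[u]_j,\cA)+O(1).$$
\item There is a random variable $B\geq1$ with $\Ex B=O(1)$ such that $D\rho_s$ and $D^2\rho_s$ are $O(B^2)$ on the unit ball about $G$.
\end{enumerate}
\end{lemma}

\proof Let $\nu$ be the conditional law of $G$ given $\cA$ and $u+rG$. By Bayes' formula,
$$\rho_s(G+y)=-y+\nabla_y\ln\int e^{-x\cdot y}\,d\nu(x).$$
So $-\rho_s(G)$ is the mean of $\nu$. The matrix $\Id+D\rho_s(G+y)$ is the covariance of the probability measure proportional to $e^{-x\cdot y}d\nu(x)$, and $-D^2\rho_s(G+y)$ is its third central moment. This gives (3) with $B=\int e^{2|x|}d\nu$, for which $\Ex B=\Ex e^{2|G|}$. It also gives
$$\Ex\tr(\Id+D\rho_s(G))=m-\Ex|\rho_s(G)|^2 .$$

By de Bruijn's identity \cite[\S17.7]{CT}, the right side is the derivative of $I(u;u+rG\mid\cA)$ with respect to $s$. For integer $s$ this information is $H([u]_s\mid\cA)+O(1)$, because $H([u]_s\mid u+rG)$ and $I(u;u+rG\mid[u]_s,\cA)$ are bounded. This proves (1).

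The vectors $\rho_s(G)$ and $\rho_s[u|\cB](G)$ are conditional expectations of $-G$ with respect to nested $\sigma$-algebras. So the integrand in (2) is the difference of their mean squares, and (2) follows from (1).\qed

\subsection{Drift between two curves}
From now on the maps are non-exceptional. In setting (I) we assume that $f$ is not real, and in setting (II) that $f$ and $g$ are not related.

\begin{prop}\label{drift}
If $\Gamma>0$, then $\beta\geq1$. In setting {\rm(II)}, if $\Gamma>\min\{\Gamma(X),\Gamma(Y)\}$, then $\beta\geq2$.
\end{prop}

\proof {\em Step 1: curves with the same recent past.} The map $v^{-1}(\Phi_q-z)$ is tangent to the identity at $0$. So it sends a neighbourhood of $0$ in $U$ to the graph of a power series $\sum_{l\geq2}A_l(q)\xi^l$ from $U$ to $W$. Each $A_l$ is a bounded Borel function with values in $\K$. In setting (II), for instance, $2A_2$ is the difference of the nonlinearities of the two coordinates of $\Phi_q$ at $0$.

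Suppose that every $A_l$ is $\F_0$-measurable modulo null sets. Then almost every conditional measure of $P$ given $\F_0$ is carried by points $q$ with the same germ $\Phi_q(U)$. In setting (II) this germ is the graph of a map $\sigma$ for which the histories of $q$ satisfy \eqref{adapted}. In setting (I) the germ is a real-analytic arc. Let $\sigma$ be the holomorphic germ which equals complex conjugation on it. Then the history of $q$ and its complex conjugate satisfy \eqref{adapted} for the pair $(f,\bar f)$. In both cases Theorem \ref{rigid} shows that the conditional measure is carried by a countable set. This contradicts Proposition \ref{past}.

Let $p\geq2$ be the least index for which $A_p$ is not $\F_0$-measurable. After removing an invariant null set, $A_2,\dots,A_{p-1}$ are functions of $(z,v)$.

Suppose that $T^{-i}q$ and $T^{-i}\tilde q$ have the same $(z,v)$, and put
$$\Delta=A_p(T^{-i}\tilde q)-A_p(T^{-i}q).$$
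The map $h_0=\Phi_{T^{-i}q}^{-1}\circ\Phi_{T^{-i}\tilde q}$ is tangent to the identity, and $\tau(h_0(\xi))=\Delta\xi^p+O(|\xi|^{p+1})$ for $\xi\in U$. Let $h(\xi)=2^ih_0(2^{-i}\xi)$. For large $i$ we have, uniformly on $|\xi|\leq10$,
\begin{equation}\label{transition}
\begin{gathered}
\Phi^*_{\tilde q}=\Phi^*_q\circ h,\qquad\|h-\mathrm{id}\|_{C^1}=O(2^{-i}),\\
\tau(h(\xi))=2^{-(p-1)i}\big(\Delta\xi^p+O(2^{-i})\big)\quad\text{for }\xi\in U .
\end{gathered}
\end{equation}

\medskip
{\em Step 2: two points on one curve.} Let $k$ be a large even integer, and put $j=(p-1)k$ and $J=j+k/2$. Define
$$c=[z]_j,\qquad a=(c,[v]_k),\qquad u=-\tau(\Phi_q^{-1}(c)).$$
Thus $u$ is the transverse position of $z$ relative to $c$. By \eqref{neighbour}, the difference $u-t$ is a function of $(\omega,a)$.

Let $(q',\zeta')$ be a copy of $(q,\zeta)$, conditionally independent given $\ell$, with $t$ independent of both. Then $q'=q+\xi$, where $\xi=\zeta'-\zeta\in U$. The triple $(q',\zeta',t)$ has the same law as $(q,\zeta,t)$, and it has the same $\omega$. Define $z',v',c',a',u'$ from $q'$. We claim that
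\begin{align}
H(a\mid\omega,[t]_j)-H(a\mid\omega,t)&=o(k),\label{e1}\\
I([u]_J;\omega\mid a)&=o(k),\label{e2}\\
H(a'\mid\F_k)-H(a'\mid q)&=o(k),\label{e3}
\end{align}
where $\F_k$ refers to the variable $q$.

By ($*$) and Proposition \ref{measure}, both terms of \eqref{e1} are $\Gamma j+o(k)$.

For \eqref{e2}, note that $u=\tau(v^{-1}(z-c))+O(2^{-2j})$. So $a$ and $[z]_J$ determine $u$ up to $O(2^{-J})$. Also $H(a\mid\omega,c)=O(1)$ by ($*$). Therefore
\begin{align*}
I([u]_J;\omega\mid a)&\leq H([z]_J\mid a)-H([z]_J\mid\omega,a)+O(1)\\
&\leq I([z]_J;\omega\mid c)+O(1)\leq I([z]_J;\omega)+O(1).
\end{align*}
This is $o(k)$ by Proposition \ref{past}.

For \eqref{e3}, we have $H(a'\mid q)\geq H(a'\mid q,\zeta)=H(a'\mid\ell)\geq\Gamma j-O(1)$. Now fix a point $q_1$ in an atom of $\F_k$. If $q$ lies in this atom, then by \eqref{transition} the point $z'\in Z$ is within $O(2^{-j})$ of one of the curves $\Phi^*_{q_1}(U\cap B(0,10))$. By Lemma \ref{cover}, $c'$ takes at most $2^{\Gamma j+o(k)}$ values on the atom. By \eqref{transition} again, $c'$ and the indices determine $v'$ up to $O(2^{-k})$. So $H(a'\mid\F_k)\leq\Gamma j+o(k)$, which proves \eqref{e3}.

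\medskip
{\em Step 3: an approximate period.} Let $s$ be uniform in $[j,J]$ and independent of the variables above. Put $r=2^{-s}$ and
$$\rho=\rho_s[t|\omega],\qquad\rho_1=\rho_s[u|a],\qquad\rho_2=\rho_s[u'|a'].$$
We write $\approx$ when a difference tends to $0$ in probability as $k\to\infty$.

We have $\rho_s[t|\omega,a]=\rho_s[u|\omega,a]$. By Lemma \ref{gauss}(2) with \eqref{e1} and \eqref{e2}, the value of this function at $G$ is close in mean square to both $\rho(G)$ and $\rho_1(G)$. The same holds with primes. Hence
\begin{equation}\label{scores}
\rho_1(G)\approx\rho(G)\approx\rho_2(G).
\end{equation}
These relations persist if $G$ is replaced by $G+w$, where $w$ is any uniformly bounded random vector and $G$ is independent of $w$ and the other variables jointly. Indeed, conditionally on those variables, the law of $G+w$ has a density with respect to that of $G$ which is bounded in $L^2$.

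Fix a large integer $L$, and put $i=\lfloor s/(p-1)\rfloor+L\geq k$. For each $s$, take a copy of the tuple $(q,\zeta,q',\zeta',t)$ which is conditionally independent of the original given $\F_i$ and $a'$. Mark its variables with a tilde. Then $\tilde a=a$ and $\tilde a'=a'$, and \eqref{transition} applies to $q$ and $\tilde q$.

Put $w_1=(\tilde u-u)/r$ and $w_2=(\tilde u'-u')/r$. The conditional densities defining $\rho_1$ and $\rho_2$ depend only on $a$ and $a'$. So
$$\tilde\rho_1(w)=\rho_1(w+w_1),\qquad\tilde\rho_2(w)=\rho_2(w+w_2).$$

We compute the two shifts. With $\eta=\Phi_{\tilde q}^{-1}(c)=O(2^{-j})$ we have
$$\tilde u-u=\tau(h(\eta)-\eta)=O(2^{-i-j}).$$
The indices in \eqref{neighbour} are the same for $(q,q')$ and for $(\tilde q,\tilde q')$, since $\tilde v=v$ and $\tilde a'=a'$. With $\eta'=(\Phi^*_{\tilde q})^{-1}(c')=\tilde\xi+O(2^{-j})$ we therefore have
$$\tilde u'-u'=\tau(h(\eta')-\eta')=\tau(h(\tilde\xi))+O(2^{-i-j}).$$
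Moreover $\tilde\xi=\xi+O(2^{-k})$ and $2^{-i-j}/r\leq2^{-k/2}$. Hence
$$w_1=o(1),\qquad w_2=\lambda\Delta\xi^p+o(1),\qquad\lambda=2^{s-(p-1)i}\asymp2^{-(p-1)L}.$$

Apply \eqref{scores} to the original and to the copy:
\begin{align*}
\rho(G)\approx\rho_1(G)=\tilde\rho_1(G-w_1)&\approx\tilde\rho_2(G-w_1)\\
&=\rho_2(G+w_2-w_1)\approx\rho(G+w_2-w_1).
\end{align*}
Call a random variable $V_{k,L}$ {\em negligible} if
$$\lim_{L\to\infty}\limsup_{k\to\infty}\operatorname{Prob}(|V_{k,L}|>\eps)=0\quad\text{for every }\eps>0 .$$
Expand $\rho$ at $G$ and divide by $\lambda$. By Lemma \ref{gauss}(3) the quadratic remainder contributes $O(B^2\lambda)$. We conclude that
\begin{equation}\label{kernel}
D\rho(G)\,(\Delta\xi^p)\quad\text{is negligible.}
\end{equation}

\medskip
{\em Step 4: the period is not zero.} Let $\kappa_q$ be the conditional law of $A_p$ given $\F_0$, translated by $-A_p(q)$. We claim that the conditional law of $\Delta$, given $s$ and the original tuple, is close to $\kappa_{T^{-i}q}$. Precisely, their Wasserstein distance tends to $0$ in mean as $k\to\infty$.

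Up to a common translation, the two laws are those of $A_p\circ T^{-i}$ given $(\F_i,a')$ and given $\F_i$. Fix an integer $n$. Each value of $i$ has probability $O(1/k)$. By telescoping and \eqref{e3}, the mean over $s$ of
$$I(a';\F_{i+n}\mid\F_i)=H(a'\mid\F_i)-H(a'\mid\F_{i+n})$$
tends to $0$. By Pinsker's inequality, the two conditional measures are close in total variation on $\F_{i+n}$, in mean. By \eqref{transition}, $\F_{i+n}$ determines $A_p\circ T^{-i}$ up to $O(2^{-n})$. Letting $n\to\infty$ proves the claim.

Choose a Borel function $b(q)$ with values in the support of $\kappa_q$, nonzero whenever that support is not $\{0\}$. By the choice of $p$, we have $b\neq0$ on a set of positive measure.

For $\eps>0$, the conditional probability that $|\Delta-b(T^{-i}q)|<2\eps$ is at least
$$\kappa_{T^{-i}q}\big(B(b(T^{-i}q),\eps)\big),$$
up to an error which tends to $0$ in probability. This lower bound is almost surely positive, and by invariance its law does not depend on $k$ or $L$. The variables $D\rho(G)$, $\xi$ and $b(T^{-i}q)$ do not involve the copy, and $D\rho(G)$ is bounded in probability. Hence \eqref{kernel} implies that $D\rho(G)(b(T^{-i}q)\xi^p)$ is negligible.

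By ergodicity there is almost surely a least $n\geq0$ with $b(T^{-n}q)\neq0$. Call this value $b^*(q)$. Apply the last conclusion with $L+n$ in place of $L$, for each fixed $n$. We obtain that
\begin{equation}\label{kernel2}
D\rho(G)\,\big(b^*(T^{-i}q)\,\xi^p\big)\quad\text{is negligible.}
\end{equation}

\medskip
{\em Step 5: conclusion.} By Lemma \ref{gauss}(1) and Proposition \ref{measure}(3),
\begin{equation}\label{trace}
\lim_{k\to\infty}\Ex\tr(\Id+D\rho(G))=\beta .
\end{equation}
Since $\Gamma>0$, Proposition \ref{measure}(1) gives $\xi\neq0$ almost surely. The laws of $\xi$ and of $b^*(T^{-i}q)$ do not depend on $k$ or $L$. So \eqref{kernel2} provides a unit vector $w$ with $D\rho(G)w$ negligible. As $\Id+D\rho(G)$ is positive semidefinite, its trace is nonnegative and at least $1-|D\rho(G)w|$. Thus $\beta\geq1$.

Now suppose that we are in setting (II), with $\Gamma>\Gamma(X)$, say. Rotating the variable of a chain gives another chain. So the set of $\xi\in U$ with $|\xi|\leq2$ and $q+\xi\in M$ meets each real line through $0$ in dimension at most $\Gamma(X)$. By Proposition \ref{measure}(1), the conditional law of $\xi$ given $(q,\zeta)$ vanishes on all these lines.

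Take two conditionally independent samples $\xi_1,\xi_2$ of this law. Then $\xi_1^p$ and $\xi_2^p$ are almost surely linearly independent over $\R$, and their joint law does not depend on $k$ or $L$. Statement \eqref{kernel2} holds for each of them, with the same $\rho$ and $b^*$. So $D\rho(G)$ itself is negligible, and \eqref{trace} gives $\beta\geq2$.\qed

\subsection{Proofs of the theorems}
Propositions \ref{measure}(3) and \ref{drift} give three inequalities. If $f$ is neither exceptional nor real, then
\begin{equation}\label{one}
\Gamma(X)\leq\max\{0,\dim X-1\}.
\end{equation}
If $f$ and $g$ are non-exceptional and not related, then
\begin{align}
\Gamma(X,Y)&\leq\max\{0,\ \dim X+\dim Y-1\},\label{two}\\
\Gamma(X,Y)&\leq\max\big\{\min\{\Gamma(X),\Gamma(Y)\},\ \dim X+\dim Y-2\big\}.\label{three}
\end{align}

\medskip
{\bf Proof of Theorem \ref{curves}.} Apply Lemma \ref{cover} to finitely many subarcs covering $X\cap\gamma$, and use \eqref{one}.\qed

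\medskip
{\bf Proof of Theorem \ref{main}.} Apply Lemma \ref{cover} to the map $x\mapsto(x,\sigma(x))$ on finitely many small discs covering $A$. This gives $\bdim A\leq\Gamma(X,Y)$, so (2) follows from \eqref{two}.

For (1), suppose that $\Gamma(X,Y)>\max\{0,\dim X+\dim Y-2\}$. By \eqref{three}, both $\Gamma(X)$ and $\Gamma(Y)$ are at least $\Gamma(X,Y)>0$. If $g$ is not real, \eqref{one} then gives $\dim Y>1$. So $\dim Y\geq1$ in either case. Now \eqref{one} for $f$ gives
$$\Gamma(X,Y)\leq\dim X-1\leq\dim X+\dim Y-2,$$
a contradiction.\qed

\medskip
{\bf Proof of Theorem \ref{inclusion}.} Since $g$ is hyperbolic, $Y=J(g)$ has dimension less than $2$; see \cite{Su}. So $J(f)\neq\P^1$, and $f$ is not exceptional.

By \cite[Theorem 1 and the paragraph after Corollary 1]{EvS}, every open set meeting $J(f)$ contains a repelling periodic point with non-real multiplier. Choose one, $x$, outside the forward orbits of the critical points. A homoclinic orbit of $x$ gives an iterate $f^n$ and two inverse branches of it which map a disc $D_0$ to disjoint relatively compact subsets of $D_0$. We may choose $n$ so that one branch fixes $x$ with non-real multiplier.

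Let $X$ be the Cantor set generated by these branches. It is expanding for $f^n$, and it carries an Ahlfors regular measure of dimension $\dim X>0$. No conformal map of $D_0$ sends $X$ into a circle or a line, because orbits of the first branch spiral into $x$.

We claim that $\Gamma(X)<\dim X$. There is an integer $l$ such that, for every $q\in M_X$ and every cylinder of $X$ of depth at least $l$, the arc $\Phi_q([-1,1])$ misses one of its subcylinders $l$ levels deeper. Otherwise, rescaling the cylinders and passing to a limit would give a conformal map of $D_0$ sending $X$ into a line. So the cylinders meeting the arc lose a fixed proportion of their measure every $l$ levels. Hence, for some $\eta>0$ independent of $q$, only $O(r^{\eta-\dim X})$ cylinders of diameter comparable to $r$ meet the arc. This proves the claim.

The point $x$ has infinitely many iterated preimages in a compact subset of $D$, and none of them is precritical. Composing the given map with suitable inverse branches of $f$, we obtain a conformal map of $D_0$ which sends $X$ into $Y$. In particular $Y$ is not a circle, so the hyperbolic map $g$ is not exceptional. By Lemma \ref{cover}, $\Gamma(X,Y)\geq\dim X$. If $f$ and $g$ were not related, then \eqref{three} would give $\Gamma(X,Y)<\dim X$.\qed

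\bigskip

\end{document}
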